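\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tO}{\widetilde O}
\let\subset\subseteq

\title{Decomposing sparse pseudorandom graphs into triangle-factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\alpha>0$ there is $\eps>0$ with the following property. Let $G$ be a large $d$-regular graph on $n$ vertices, with $d$ even and $3\mid n$, in which each edge lies in at least $\alpha d^2/n$ triangles. If the nontrivial eigenvalues of $G$ are at most $\eps d^3/n^2$ in absolute value, then the edge set of $G$ can be partitioned into triangle-factors. The eigenvalue condition is best possible up to the value of $\eps$, throughout the range of densities in which it can hold. It differs from the condition $\lambda\le\eps d^2/n$ for a single triangle-factor, conjectured by Krivelevich, Sudakov and Szab\'o and proved by Morris, because of a parity obstruction.
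\end{abstract}

\maketitle

\section{Introduction}

Much work on pseudorandom graphs aims at the weakest eigenvalue condition that forces a given spanning structure. In this paper we determine, up to a constant factor, the condition under which the whole edge set can be partitioned into triangle-factors.

A $d$-regular graph on $n$ vertices is an \emph{$(n,d,\lambda)$-graph} if all its eigenvalues other than the largest lie in $[-\lambda,\lambda]$; see~\cite{KS} for a survey. Let $e(U,U')$ count the adjacent pairs in $U\times U'$. The parameter $\lambda$ governs the edge distribution as follows.

\begin{theorem}[Expander mixing lemma~\cite{AC}]\label{thm:EML}
Any two vertex sets $U$, $U'$ of an $(n,d,\lambda)$-graph satisfy $\big|e(U,U')-d|U||U'|/n\big|\le\lambda\sqrt{|U||U'|}$.
\end{theorem}

A \emph{triangle-factor} is a set of vertex-disjoint triangles that covers every vertex. Krivelevich, Sudakov and Szab\'o~\cite{KSS} conjectured that $\lambda\le\eps d^2/n$ and $3\mid n$ guarantee one, which is optimal by Alon's triangle-free graphs~\cite{Alon}. Under this condition Han, Kohayakawa and Person~\cite{HKP} covered all but $n^{1-\Omega(1)}$ vertices by disjoint triangles, and Nenadov~\cite{Nen} found a triangle-factor when $\lambda$ is smaller by a factor of $\log n$. Morris~\cite{Morris} then proved the conjecture. He showed more generally that $\lambda\le\eps_td^{t-1}/n^{t-2}$ forces a $K_t$-factor, and Han, Ihringer and Van Maldeghem~\cite{HIV} recently showed that this is also optimal for $t=4$.

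The argument in~\cite{HKP} produces $n^{\Omega(1)}$ fractional triangle-factors that together put weight at most one on each edge. The strongest conclusion of this kind that one could hope for is a partition of the edge set into $d/2$ genuine triangle-factors. For complete graphs this is Kirkman's schoolgirl problem, solved by Ray-Chaudhuri and Wilson~\cite{RW}. Ferber and Jain~\cite{FJ} obtained the analogous partition of $(n,d,\lambda)$-graphs into perfect matchings.

For triangles, the known results use other kinds of hypotheses. Keevash~\cite{Kee1,Kee2} found triangle decompositions, and also resolvable ones, in \emph{typical} graphs, where every set of at most $h$ vertices has the expected number of common neighbours; see also~\cite{GKLO,KSt}. Here $h$ is a large constant and the density is at least $n^{-c}$ for a very small $c>0$. Delcourt, Kelly and Postle~\cite{DKP} decomposed \emph{random} regular graphs of degree at least $n^{2/3+\eps}$ into triangles, and Delcourt and Postle~\cite{DP2} settled Nash-Williams' minimum degree conjecture. A decomposition theorem for tripartite graphs under a combinatorial pseudorandomness condition appears in~\cite{Rota}. To our knowledge, no eigenvalue condition was known to force even a triangle decomposition in sparse graphs.

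An edge lying in no triangle is a local obstruction that eigenvalues need not detect, since changing the edges at one vertex moves them by only $O(\sqrt d)$. We therefore assume that each edge lies in at least a small constant fraction of the expected number of triangles.

\begin{theorem}[Main result]\label{thm:main}
For every $\alpha\in(0,1]$ there are $\eps>0$ and $n_0$ such that the following holds. Let $G$ be an $(n,d,\lambda)$-graph with $n\ge n_0$, with $d\ge2$ even, with $3\mid nd$ and with
\[
\lambda\le\eps\, d^3/n^2 .
\]
Suppose that each edge of $G$ lies in at least $\alpha d^2/n$ triangles. Then $G$ has a triangle decomposition. If $3\mid n$, the decomposition can be chosen to split into $d/2$ triangle-factors. Otherwise it can be chosen to split into $d/2+1$ sets of vertex-disjoint triangles.
\end{theorem}

When $\lambda=O(\sqrt d)$, the eigenvalue condition says that $d$ is at least a large constant times $n^{4/5}$. The assumption on triangles follows from the eigenvalue condition if all edges lie in the same number of triangles, as they do in strongly regular and in edge-transitive graphs. Our second result shows that the bound on $\lambda$ cannot be improved.

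\begin{theorem}\label{thm:lower}
Let $q\ge4$ be a power of $2$ and let $s\ge1$ be an integer. There is an $(n,d,\lambda)$-graph with
\[
n=s(q^2-1)q^3,\qquad d=s(q^2-2)q^2-2,\qquad\lambda=sq^2+2
\]
that has no triangle decomposition, although each of its edges lies in at least $s(q^2-3)q-4$ triangles.
\end{theorem}

Here $3\mid n$ and $d$ is even. As $q\to\infty$ we have $\lambda=(1+o(1))d^3/n^2$, and each edge lies in at least $(1-o(1))d^2/n$ triangles. Varying $q$ and $s$ covers, up to constant factors, all degrees $d\ge n^{4/5}$.

If we drop the assumption on triangles, we still pack triangle-factors into all but very few edges at each vertex.

\begin{corollary}\label{cor:pack}
There are $\eps>0$ and $n_0$ such that every $(n,d,\lambda)$-graph with $n\ge n_0$, $d>0$, $3\mid n$ and $\lambda\le\eps d^3/n^2$ contains at least $d/2-20\lambda^2n^2/d^3-11$ edge-disjoint triangle-factors.
\end{corollary}

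Proofs of decomposition theorems usually embed absorbers one vertex at a time, in common neighbourhoods of vertices chosen earlier. This is not available to us: under the hypotheses of Theorem~\ref{thm:main}, two prescribed nonadjacent vertices may have no common neighbour at all. What we do have is that the common neighbourhood of \emph{most} pairs contains a large expander. Our absorbers are built from random walks in these expanders. In the graphs of Theorem~\ref{thm:lower}, it is this expansion that fails.

Section~\ref{sec:tools} contains tools and notation, and Section~\ref{sec:outline} describes the proof of Theorem~\ref{thm:main}. The three main lemmas are proved in Sections~\ref{sec:frac}--\ref{sec:global} and combined in Section~\ref{sec:main}. We prove Theorem~\ref{thm:lower} in Section~\ref{sec:lower} and close with some questions in Section~\ref{sec:remarks}.

\section{Tools and auxiliary results}\label{sec:tools}

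For a function $\phi$ and a set $U$ we write $\phi(U)=\sum_{u\in U}\phi(u)$. The norm $\|\phi\|$ of a function is its maximum absolute value, and the norm of a matrix is its spectral norm. We always take $n$ to be large.

\subsection{Probabilistic techniques}

We need the following form of Pippenger's theorem.

\begin{theorem}[Ehard, Glock and Joos~\cite{EGJ}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $r\ge2$ and $\zeta=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $\cH$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\zeta^2})$ edges. Given at most $\exp(\Delta^{\zeta^2})$ functions $\omega\colon E(\cH)\to\RR_{\ge0}$, each with $\omega(E(\cH))\ge\|\omega\|\Delta^{1+\delta}$, there is a matching $M$ with $\omega(M)=(1\pm\Delta^{-\zeta})\omega(E(\cH))/\Delta$ for all of them.
\end{theorem}

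Besides Chernoff's bounds, we use Janson's inequality~\cite[Theorem~2.14]{JLR} in the following form. Let $N$ count the members of a set family that lie in a random set with independent elements. If $N$ has mean $\mu$ and each member meets at most $k$ members (itself included), then $\PP[N\le\mu/2]\le e^{-\mu/(8k)}$. Also, suppose that $Y_1,\dots,Y_m\in[0,b]$ and that the expectation of $Y_i$ given the past is at most a constant $a_i$. Since $e^x\le1+2x$ on $[0,1]$, Markov's inequality applied to $\exp(\sum Y_i/b)$ gives
\begin{equation}\label{eq:tail}
\PP\Big[\sum Y_i\ge2\sum a_i+t\Big]\le e^{-t/b}.
\end{equation}

\begin{lemma}\label{lem:choose}
Let $\Gamma_1,\dots,\Gamma_m$ be random subsets of a finite set $\Omega$, each of size at most $\log^2n$, where $m\le n^3$. Put $\mu_i(f)=\PP[f\in\Gamma_i]$. Let $U\subset\Omega$ and $n^{-1/4}\le\theta\le\log^{-3}n$, and suppose that
\[
\|\mu_i\|\le n^{-1/3},\qquad\mu_i(U)\le1/4,\qquad\Big\|\sum_j\mu_j\Big\|\le\theta
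\]
for all $i$. Let $\cW$ be a family of at most $n^3$ functions $\Omega\to[0,n^{-1/3}]$. Then the $\Gamma_i$ have pairwise disjoint outcomes whose union $B$ avoids $U$ and satisfies $\phi(B)\le\theta(4\phi(\Omega)+1)$ for all $\phi\in\cW$.
\end{lemma}

\begin{proof}
Add the $\mu_i$ to $\cW$. Sample the $\Gamma_i$ in turn, each conditioned on avoiding $U$ and the earlier sets, and stop if one of the required bounds is violated. Before we stop, the event on which we condition has probability at least $3/4-\theta(4\log^2n+1)\ge1/2$. So for $\phi\in\cW$ we may apply~\eqref{eq:tail} to $Y_i=\phi(\Gamma_i)$, with $\sum a_i\le2\theta\phi(\Omega)$, $b=n^{-1/3}\log^2n$ and $t=\theta$. By a union bound, with positive probability we never stop.
\end{proof}

\subsection{Cycle bases}

The next lemma is the decongestion lemma of Freedman and Hastings~\cite{FH}. We include their argument.

\begin{lemma}\label{lem:FH}
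Every graph on $n$ vertices has a family of cycles that spans its cycle space over $\FF_2$ and covers each edge $O(\log^2n)$ times.
\end{lemma}

\begin{proof}
While the graph has a cycle, split its $2$-core into \emph{threads}, that is, maximal paths or cycles whose inner vertices have degree two. A multigraph of minimum degree three on at most $n$ vertices has a cycle of length at most $k=2\log_2n+2$. Hence some cycle consists of at most $k$ threads. Record it, pick one of its threads uniformly at random, and delete an edge of that thread. The recorded cycles form a basis. The edges of the chosen thread lie on no later cycle, so a given edge lies on more than $\lceil3k\log n\rceil$ recorded cycles with probability at most $n^{-3}$.
\end{proof}

\subsection{Properties of $(n,d,\lambda)$-graphs}\label{sec:setup}

Until the end of the proof of Theorem~\ref{thm:main}, we fix $G$ as in that theorem and write $V=V(G)$. Let $\eta>0$ be a sufficiently small absolute constant, and set
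\[
\xi=\alpha\eta^2,\quad\eps=\xi/4,\quad p=d/n,\quad\tau=p^2n,\quad\beta=\xi p\tau,\quad D=d\tau/2 .
\]
Constants in $O(\cdot)$ are absolute; in particular they do not depend on $\eta$. The notation $\tO(\cdot)$ also hides powers of $\log n$ and constants depending on $\alpha$ and $\eta$.

If $d\le n/2$, then the trace of $A_G^2$ gives $\lambda^2\ge d/2$, and so $d^5\ge n^4$. Thus in every case
\begin{equation}\label{eq:sizes}
d\ge n^{4/5},\qquad\tau\ge n^{3/5},\qquad p\tau\ge n^{2/5}.
\end{equation}

A pair of distinct vertices is \emph{typical} if it has $(1\pm\eta/2)\tau$ common neighbours in $G$. Let $H$ be the spanning subgraph of $G$ whose edges are the typical ones. From now on $N(x)$, $N(x,y)$ and $N(x,y,z)$ denote (common) neighbourhoods \emph{in $H$}. Let $J$ be the all-ones matrix.

\begin{lemma}\label{lem:H}
The graph $G-H$ has maximum degree at most $\beta$, and $\|A_H-pJ\|\le\beta$. Moreover, the following hold.
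\begin{enumerate}[label=\upshape(\alph*)]
\item For each $x$, all but at most $\beta$ vertices $y$ form a typical pair with $x$. Typical pairs satisfy $|N(x,y)|=(1\pm\eta)\tau$, and every edge $xy$ of $G$ satisfies $|N(x,y)|\ge\alpha\tau/2$.
\item For each $x$ and each $g\colon N(x)\to[-1,1]$, all but at most $\beta$ vertices $y$ satisfy $g(N(x,y))=p\,g(N(x))\pm\eta\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $A_G-pJ$, which has norm at most $\lambda$, to the indicator vector of $N_G(x)$. This shows that at most $4\lambda^2d/(\eta\tau)^2+1\le\beta/2$ vertices fail to form a typical pair with $x$. The first two claims and~(a) follow, since $\beta\le\alpha\eta^2\tau$. For any $g\colon V\to\RR$ we now have
\begin{equation}\label{eq:var}
\sum_y\big(g(N(y))-p\,g(V)\big)^2\le\beta^2\sum_yg(y)^2 .
\end{equation}
So the number of exceptions in~(b) is at most $\beta^2d/(\eta\tau)^2\le\beta$.
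\end{proof}

In particular, $H$ satisfies the conclusion of Theorem~\ref{thm:EML} with $\beta$ in place of $\lambda$.

For a typical pair $\{a,b\}$, the \emph{core} $K(a,b)$ is the largest subset of $N(a,b)$ that induces a subgraph of $H$ of minimum degree at least $p\tau/2$. Let $\ell=\lceil\log n\rceil$. A \emph{bridge} from $v$ to $v'$ in $K(a,b)$ is a simple random walk $w_0,\dots,w_{4\ell}$ in $H[K(a,b)]$ from $w_0=v$, conditioned on $w_{4\ell}=v'$. We write $\nu$ for the stationary distribution of the walk.

\begin{lemma}\label{lem:core}
Let $\{a,b\}$ be typical and let $K=K(a,b)$. Then $|N(a,b)\setminus K|\le\eta\tau$, the graph $H[K]$ has $\Theta(p\tau^2)$ edges, and $1/(4\tau)\le\nu(v)=O(1/(p\tau))$ for $v\in K$. Bridges exist between any $v,v'\in K$ and satisfy the following.
\begin{enumerate}[label=\upshape(\alph*)]
\item For $0<i<4\ell$, the probability that $w_i$ equals a given vertex, or equals $w_j$ for a given $j\ne i$, is at most $4/(p\tau)$.
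\item If $(v,v')$ is drawn from a measure whose two marginals are at most $M\nu$, then each step $w_{i-1}w_i$ equals any given edge with measure $O(M/(p\tau^2))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Delete vertices of degree less than $p\tau/2$ from $H[N(a,b)]$ one at a time. Suppose that the set $U$ of deleted vertices reaches size $\lceil\eta\tau\rceil$. Then fewer than $|U|p\tau/2$ edges join $U$ to $N(a,b)\setminus U$. But mixing gives at least $(1-3\eta-\xi\sqrt{2/\eta})|U|p\tau$ such edges, a contradiction. Mixing also shows that $2e(H[K])=(1\pm O(\eta))p\tau^2$, which gives the bounds on $\nu$.

The normalized adjacency matrix of $H[K]$ is within $\beta/(p\tau/2)=2\xi$ of a matrix of rank one. So the transition matrix $P$ satisfies
\[
|P^k(u,u')/\nu(u')-1|\le(2\xi)^k/\sqrt{\nu(u)\nu(u')}\le1/3\qquad\text{for }k\ge\ell .
\]
Fix $k\in\{0,\ell,2\ell,3\ell\}$ and sum over $w_{k+1},\dots,w_{k+\ell-1}$. By this estimate and reversibility, the joint law of $(w_0,\dots,w_k)$ and $(w_{4\ell},\dots,w_{k+\ell})$ is at most twice that of two independent unconditioned walks from $v$ and $v'$. We can choose $k$ so that these two segments contain any two given positions, or any given step. Now (a) follows from the minimum degree of $H[K]$, and (b) from stationarity.
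\end{proof}

\subsection{Blocks}\label{sec:blocks}

Let $C$ be a set of $d/2$ \emph{colours} if $3\mid n$, and of $d/2+1$ colours otherwise. A \emph{slot} is a pair $(v,c)\in V\times C$. Our \emph{elements} are the members of
\[
\Omega=E(G)\cup(V\times C),\qquad\text{and we put}\qquad\Omega_H=E(H)\cup(V\times C).
\]
For a triangle $T=xyz$ of $G$ and a colour $c$, the \emph{block} $(T,c)$ is the set $\{xy,yz,zx,(x,c),(y,c),(z,c)\}$. A set of elements is \emph{tileable} if it is a disjoint union of blocks. Suppose that a tileable set contains $E(G)$. Then we have a triangle decomposition in which triangles of the same colour are vertex-disjoint. If $3\mid n$, each vertex lies in $d/2=|C|$ triangles, so each colour class is a triangle-factor.

Define the \emph{class} of an element, in the group $\ZZ^V\oplus(\ZZ/3\ZZ)^C$, by
\[
[uv]=u+v,\qquad[(v,c)]=c-2v,
\]
and extend this linearly to $\ZZ^\Omega$. We identify sets with their indicator vectors. A vector of class zero is \emph{divisible}. Blocks, and hence tileable sets, are divisible.

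For $e\in\Omega_H$, let $\cQ(e)$ be the set of blocks inside $\Omega_H$ that contain $e$. For an edge $e=xy$ of $G-H$, fix $\lceil\alpha\tau/2\rceil$ vertices $w\in N(x,y)$ and let $\cQ(e)$ consist of the corresponding blocks $(xyw,c)$, $c\in C$. For $f\neq e$, let $\pi(e,f)$ be the proportion of blocks in $\cQ(e)$ that contain $f$, and put $\pi(e,e)=0$.

We call a nonnegative $\Omega\times\Omega$ matrix \emph{spread} if its entries are $\tO(n^{-2/5})$ and its row and column sums are $\tO(1)$. Sums and products of boundedly many spread matrices are spread.

\begin{fact}\label{fact:pi}
We have $|\cQ(e)|=(1\pm2\eta)D$ for $e\in\Omega_H$, and $|\cQ(e)|\ge\alpha D/2$ for all $e$. Two elements lie in at most $d$ common blocks. The matrix $\pi$ has entries $O(1/(\alpha\tau))$ and row and column sums $O(1)$, so it is spread. The edges of $G-H$ contribute $O(\eta)$ to each column sum.
\end{fact}

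\begin{proof}
An element of $\Omega_H$ lies in $O(\beta d)$ blocks that contain an edge of $G-H$, and $\beta d/(\alpha D)=O(\eta)$. This gives the last claim. The others are immediate from Lemma~\ref{lem:H}.
\end{proof}

\section{Proof outline}\label{sec:outline}

Suppose that $3\mid n$, so that we have to tile $\Omega$. The overall plan is that of Delcourt and Postle~\cite{DP1} and of Keevash~\cite{Kee3}. We set aside a random reserve $X\subset\Omega_H$ of density $n^{-\Omega(1)}$. We then find a small set $A$ such that $A\cup L$ is tileable for \emph{every} divisible $L\subset X$. Next we tile almost all of $\Omega\setminus(X\cup A)$, cover the remaining elements using $X$, and let $A$ absorb what is left of $X$.

For the almost perfect tiling we follow~\cite{HKP} and sample a nearly regular hypergraph from a fractional solution. The fractional solution must be far more accurate than the density of $X\cup A$. In Section~\ref{sec:frac} we show that errors can be corrected at a bounded cost in the maximum norm.

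The main work is in Section~\ref{sec:local}, where we find an absorber for an arbitrary divisible set of bounded size. A walk from $v$ to $v'$ in the core $K(a,b)$ allows us to trade the edges $av$, $bv'$ for $av'$, $bv$. This trade is available for most $4$-cycles through any given vertex. We fill closed walks with such $4$-cycles by coning to a random apex, an idea familiar from the study of coboundary expansion~\cite{Gromov}. The cone may fail at some edges, but a bootstrapping argument shows that these can be avoided in three steps.

In Section~\ref{sec:global} we assemble $A$ from these small absorbers. The link between divisible subsets of $X$ and sets of bounded size is a family of short relations in which no element is used often. It plays the part of the refined absorbers of~\cite{DP1} and the integral absorber of~\cite{Kee3}.

\section{Correcting fractional decompositions}\label{sec:frac}

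For a real weighting $y$ of the blocks, let $\partial y(e)$ be the total weight of the blocks containing $e$. Call $z\in\RR^\Omega$ \emph{balanced} if, at each vertex $v$, its sum over the edges at $v$ is twice its sum over the slots at $v$. Every $\partial y$ is balanced.

\begin{lemma}\label{lem:correct}
For every balanced $z$ supported on $\Omega_H$, there is a weighting $y$ of the blocks inside $\Omega_H$ with $\partial y=z$ and $\|y\|=O(\|z\|/D)$.
\end{lemma}

We first treat uncoloured triangles. Given a weighting of the triangles of $H$, the \emph{load} on a vertex or an edge is the total weight of the triangles containing it.

\begin{lemma}\label{lem:vertex}
There is a linear map $\Psi$ that sends each $g\colon V\to\RR$ to a weighting of the triangles of $H$ with vertex loads $g$ and with $\|\Psi g\|=O(\|g\|/D)$.
\end{lemma}

\begin{proof}
Let $\|g\|=1$, let $\bar g$ be the mean of $g$, and put $Pg(x)=g(N(x))/d$. By Lemma~\ref{lem:H}(a),
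\[
P^2g(x)=d^{-2}\sum_y|N(x,y)|g(y)=\bar g\pm O(\eta).
\]
Let $h=g-2Pg+\frac43\bar g$ and $\Psi_0g(T)=D^{-1}\sum_{x\in T}h(x)$. Up to an error $O(\eta)$, the vertex loads of $\Psi_0g$ are $h+2Ph$, which is $g-4P^2g+4\bar g\pm O(\eta)=g\pm O(\eta)$. So the linear map $E$ that sends $g$ to $g$ minus these loads satisfies $\|Eg\|\le\|g\|/2$. Take $\Psi=\Psi_0\sum_{j\ge0}E^j$.
\end{proof}

\begin{lemma}\label{lem:edge}
For every $z\colon E(H)\to\RR$ there is a weighting of the triangles of $H$ with edge loads $z$ and norm $O(\|z\|/\tau)$.
\end{lemma}

\begin{proof}
By iteration it suffices to take $\|z\|=1$ and to find a weighting of norm $O(1/\tau)$ with edge loads $z\pm O(\eta)$.

We use functions $h$ on ordered adjacent pairs $(x,y)$ of $H$, with values written $h_x(y)$. Define
\[
h^*_x(y)=h_y(x),\qquad(\Lambda h)_x(y)=\frac{h_x(N(x,y))}\tau,\qquad\bar h_x(y)=\frac{h_x(N(x))}d,
\]
and let $\Sigma h(xy)=h_x(y)+h_y(x)$. Let $\Phi h$ give each triangle $1/\tau$ times the sum of $h$ over its six ordered pairs. If $\|h\|=O(1)$, then the edge loads of $\Phi h$ are
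\begin{equation}\label{eq:loads}
\Sigma(h+\Lambda h+\Lambda h^*)\pm O(\eta).
\end{equation}
By Lemma~\ref{lem:H}(b), for each $x$ we have $(\Lambda h)_x(y)=\bar h_x(y)\pm\eta\|h\|$ for all but at most $\beta$ vertices $y$. Since $\beta\le\eta\tau$, it follows that $\Lambda^2h=\bar h\pm O(\eta)$ everywhere.

We correct $z$ in three stages. First subtract the edge loads of $\Psi g$, where $g(x)=\frac12\sum_yz(xy)$. As $\|\Psi g\|=O(1/\tau)$, we are left with a function $z'$ that has norm $O(1)$ and sums to zero at each vertex.

Second, subtract the loads of $\Phi h$, where $h_x(y)=z'(xy)/2$. By~\eqref{eq:loads} we are left with $-2\Sigma\Lambda h\pm O(\eta)$. Here $\bar h=0$. Put $u_x(y)=-2(\Lambda h)_y(x)$ if $|(\Lambda h)_y(x)|>\eta\|h\|$, and $u_x(y)=0$ otherwise. Then what is left is $\Sigma u\pm O(\eta)$, and $\sum_x|u_x(y)|=O(\beta)$ for every $y$.

Third, let $k=u-\Lambda u+\frac12\bar u$. Then $k+\Lambda k=u-\Lambda^2u+\frac12(\bar u+\Lambda\bar u)=u\pm O(\eta)$. Moreover, for every $y$,
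\[
\sum_{x\in N(y)}|k_x(y)|\le\sum_x|u_x(y)|+\frac1\tau\sum_{w\in N(y)}\sum_x|u_x(w)|+\frac1d\sum_w\sum_x|u_x(w)|=O(\beta/p)=O(\eta\tau).
\]
Hence $\|\Lambda k^*\|=O(\eta)$, and by~\eqref{eq:loads} the loads of $\Phi k$ are $\Sigma u\pm O(\eta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:correct}]
Apply Lemma~\ref{lem:edge} to the restriction of $z$ to $E(H)$, and share the weight of each triangle equally among the colours. Call the result $y_1$, and let $z'=z-\partial y_1$. Then $\|z'\|=O(\|z\|)$ and $z'$ vanishes on edges. As $z'$ is balanced, $\sum_cz'(\cdot,c)=0$. Let $y_2(T,c)$ be the weight of $T$ in $\Psi z'(\cdot,c)$. By linearity $\sum_cy_2(T,c)=0$, so $\partial y_2=z'$. Take $y=y_1+y_2$.
\end{proof}

\section{Absorbers for small sets}\label{sec:local}

An \emph{absorber} for $S\subset\Omega_H$ is a set $A\subset\Omega_H\setminus S$ such that $A$ and $A\cup S$ are both tileable. In this section we prove the following lemma.

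\begin{lemma}\label{lem:local}
There is a spread matrix $\rho$ with the following property. Every divisible $S\subset\Omega_H$ with $|S|\le210$ has a random absorber $A_S$ of size $O(\log n)$ such that $\PP[f\in A_S]\le\sum_{e\in S}\rho(e,f)$ for all $f\in\Omega$.
\end{lemma}

\subsection{Switches}

A \emph{signed set} is a vector $Z\in\{0,1,-1\}^\Omega$, and $Z^+$, $Z^-$ denote the sets on which it is positive and negative. Following~\cite{BKLO}, a \emph{transformer} for $Z$ is a set $W\subset\Omega_H$, disjoint from $Z^+\cup Z^-$, such that $W\cup Z^+$ and $W\cup Z^-$ are tileable. A transformer for $Z$ is also one for $-Z$, and the empty set is a transformer for any block.

\begin{fact}\label{fact:glue}
Let $S=Z_1+\dots+Z_k$, where $S$ is a set, the $Z_i$ are signed sets in $\Omega_H$, and each element occurs in at most two of them. Suppose that the $Z_i$ have pairwise disjoint transformers $W_i$ that avoid the supports of all the $Z_j$. Then $A=\bigcup_i(W_i\cup Z_i^-)$ is an absorber for $S$.
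\end{fact}

\begin{proof}
The sets $W_i\cup Z_i^-$ partition $A$, and the sets $W_i\cup Z_i^+$ partition $A\cup S$.
\end{proof}

Let $\{a,b\}$ be typical. We construct random transformers for two kinds of signed sets, which we call \emph{switches}.

\smallskip\noindent\emph{Edge switches.} For distinct $v,v'\in K(a,b)$, consider
\[
\square(a,v,b,v')=av-vb+bv'-v'a .
\]
Take a bridge $w_0,\dots,w_{4\ell}$ from $v$ to $v'$, and let $f_i=w_{i-1}w_i$. For each odd $i$, give $f_i$ and $f_{i+3}$ a common uniformly random colour, with indices modulo $4\ell$. Suppose that the $w_i$ are distinct and that the $2\ell$ colours are distinct. Form one family of blocks by joining the odd-numbered edges to $a$ and the even-numbered edges to $b$, each block having the colour of its edge $f_i$. Form a second family by exchanging the roles of $a$ and $b$.

Each colour is used on two disjoint edges, one odd and one even. So each family consists of disjoint blocks, and the two families cover the same slots. They also cover the same edges, except that the first covers $av$ and $bv'$ while the second covers $bv$ and $av'$. Hence the elements covered by both form a transformer for $\square(a,v,b,v')$.

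\smallskip\noindent\emph{Colour switches.} For distinct colours $c,c'$, consider
\[
(a,c)-(a,c')-(b,c)+(b,c').
\]
Choose $v$ according to $\nu$ and take a bridge from $v$ to $v$. Colour its edges as before, except that $f_1$ receives $c$ and $f_4$ receives $c'$. Suppose that the bridge is a cycle and that the random colours are distinct and differ from $c$ and $c'$. Then the two families cover the same elements, except that the first covers $(a,c)$ and $(b,c')$ while the second covers $(a,c')$ and $(b,c)$. Again we obtain a transformer.

\subsection{Hexagons}

A \emph{square} is a $4$-cycle $avbv'$ in $H$ such that $\{a,b\}$ and $\{v,v'\}$ are typical. It is \emph{good} if $v,v'\in K(a,b)$ or $a,b\in K(v,v')$, and \emph{bad} otherwise. Since $\square(a,v,b,v')=-\square(v,b,v',a)$, every good square gives an edge switch. By Lemma~\ref{lem:core},
\begin{equation}\label{eq:bad}
\text{each vertex lies in $O(\eta n\tau^2)$ bad squares.}
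\end{equation}

For an ordered edge $(x,y)$ of $H$, the \emph{random hexagon} on $(x,y)$ is obtained by choosing, uniformly and in this order,
\[
s\in N(y),\quad o\in V,\quad w\in N(x,o),\quad t\in N(s,o),\quad z\in N(x,s,o).
\]
It consists of the cycle $xystow$ and the centre $z$, and it satisfies
\begin{equation}\label{eq:hex}
xy-(xw-wo)-(ys-st+to)=\square(x,y,s,z)+\square(x,z,o,w)+\square(s,t,o,z).
\end{equation}
The hexagon is \emph{regular} if all choices can be made, all pairs among its seven vertices are typical, and $|N(x,s,o)|\ge p\tau/2$. It \emph{succeeds} if it is regular and its three squares are good. Let $F_0$ be the set of edges of $H$ for which, in some orientation, the hexagon succeeds with probability less than $1-\sqrt\eta$.

We record two estimates. Each regular outcome on $(x,y)$ has probability $O(1/(dn\tau^2\cdot p\tau))=O(1/(n\tau^4))$. Each of the three squares extends to $O(d\tau^2)$ regular hexagons, since of the three missing vertices one can be chosen in a neighbourhood and then two in common neighbourhoods of typical pairs.

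\begin{lemma}\label{lem:F0}
The graph $F_0$ has maximum degree $O(\sqrt\eta\,d)$.
\end{lemma}

\begin{proof}
If $\{x,s\}$ is typical, then by~\eqref{eq:var} only $O(\xi^2\tau)$ vertices $o$ have fewer than $p\tau/2$ neighbours in $N(x,s)$. As long as no condition has been violated, each vertex is drawn from a set of size at least $p\tau/2$, and at most $6\beta$ choices create a pair that is not typical. So on every edge the hexagon is regular with probability $1-O(\eta)$.

Now fix only one of $x$ and $y$, and call it $r$. We claim that there are $O(\eta n\tau^2\cdot d\tau^2)$ regular hexagons in which a given one of the three squares is bad. If this square contains $r$, use~\eqref{eq:bad} and the bound on extensions. Otherwise $r$ is adjacent to a vertex of the square. Choose this vertex in at most $d$ ways, and then the square by~\eqref{eq:bad}. Each of the two remaining vertices has two neighbours among those already chosen, and so has $O(\tau)$ possible values. This proves the claim.

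It follows that the failure probabilities of the ordered edges at $r$ sum to $O(\eta d)$. Markov's inequality completes the proof.
\end{proof}

For $i\ge0$, let $F_{i+1}$ be the set of edges $xy\in F_i$ for which at least $\tau/2$ vertices $w\in N(x,y)$ satisfy $xw\in F_i$ or $yw\in F_i$. Thus an edge of $F_i\setminus F_{i+1}$ lies in at least $\tau/3$ triangles of $H$ whose other two edges avoid $F_i$.

\begin{lemma}\label{lem:F3}
The set $F_3$ is empty.
\end{lemma}

\begin{proof}
Write $x\to_iy$ if at least $\tau/4$ vertices $w\in N(x,y)$ have $xw\in F_i$. If $xy\in F_{i+1}$, then $x\to_iy$ or $y\to_ix$. By Lemmas~\ref{lem:H}(b) and~\ref{lem:F0}, for each $x$ and $i$ there are at most $\beta$ vertices $y$ with $x\to_iy$.

Suppose that $xy\in F_3$, and say that $x\to_2y$. At least $\tau/4$ vertices $w$ have $xw\in F_2$, so at least $\tau/4-\beta\ge\tau/5$ vertices have $w\to_1x$. For each such $w$, at least $\tau/4$ vertices $u\in N(x)$ have $wu\in F_1$, and at least $\tau/5$ of these have $u\to_0w$. We have found $\tau^2/25$ pairs $(u,w)$ with $u\in N(x)$ and $u\to_0w$. But there are at most $d\beta=\xi\tau^2$ such pairs.
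\end{proof}

\subsection{Proof of Lemma~\ref{lem:local}}

Starting from $S$, we add and subtract blocks and switches until we reach zero. The current vector $Z$, which is always divisible, is called the \emph{remainder}. The \emph{degree} of a vertex is the sum of $Z$ over the edges at it, and the degree of a colour is the sum of $Z$ over its slots. Unless we say otherwise, colours are chosen uniformly at random.

The construction \emph{fails} if a vertex or colour drawn at random coincides with one that has already appeared, or if a requirement stated below is violated. If it does not fail, each element that we introduce contains a newly drawn vertex or colour. So $Z$ remains a signed set, and each element is introduced at most once and cancelled once.

\smallskip\noindent\emph{Step 1: avoiding $F_0$.} We perform three rounds, for $i=2,1,0$. In round $i$, cancel each edge of the remainder that lies in $F_i$, using a uniformly random block inside $\Omega_H$ whose other two edges avoid $F_i$. By Lemma~\ref{lem:F3} and induction, the edges being cancelled lie in $F_i\setminus F_{i+1}$, so there are at least $\tau/3$ triangles to choose from. Afterwards the remainder has no edge in $F_0$.

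\smallskip\noindent\emph{Step 2: cancelling the vertex degrees.} By divisibility, every vertex degree is even. Also the sum of $Z$ over all edges equals its sum over all slots, which is a multiple of $3$.

(a) Make the sum over all edges zero by adding or subtracting uniformly random blocks inside $\Omega_H$.

(b) Choose $o\in V$ uniformly. For each vertex $v$ of degree $2k\neq0$, require that $\{v,o\}$ be typical and do the following $|k|$ times. Choose a uniformly random ordered edge $xy$ of $H[K(v,o)]$ and two colours $c,c'$, and add $(oxy,c)-(vxy,c')$, multiplied by the sign of $k$. Now all vertices other than $o$ have degree zero. The degrees sum to zero, so $o$ has degree zero too.

We require that the new edges of the remainder avoid $F_0$, and we check that each does so with probability $1-O(\sqrt\eta)$. In~(a) this is clear from Lemma~\ref{lem:F0}. In~(b), fix $v$. Each triple $(o,x,y)$ has probability $O(1/(d\tau^2))$, and $O(\sqrt\eta\,d\tau^2)$ triples have $vx\in F_0$. If $ox\in F_0$, then $yo$ is an edge between $N(v,x)$ and the $F_0$-neighbourhood of $x$. By mixing, for each $x\in N(v)$ there are $O(p\tau\sqrt\eta\,d+\beta\sqrt{\tau d})=O(\sqrt\eta\,\tau^2)$ such edges. The edges $vy$ and $oy$ are symmetric.

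\smallskip\noindent\emph{Step 3: cancelling the edges.} All vertex degrees are zero, so the edges of the remainder split into closed trails $x_1y_1x_2y_2\dots x_ky_k$ with alternating signs. Choose a new $o\in V$ uniformly. On each trail choose, uniformly and independently for each $i$,
\[
w_i\in N(x_i,o),\qquad s_i\in N(y_i),\qquad t_i\in N(s_i,o).
\]
For each edge $x_iy_j$ of the trail, choose a centre uniformly from $N(x_i,s_j,o)$. This gives a random hexagon on $(x_i,y_j)$. We require that it succeed, which has probability at least $1-\sqrt\eta$ because $x_iy_j\notin F_0$.

Sum the identities~\eqref{eq:hex}, each with the sign of its edge. The paths to $o$ cancel, since each $x_i$ and each $y_j$ meets one positive and one negative edge of the trail. So the edge part of the remainder is a signed sum of edge switches. Subtract these switches, and draw a transformer for each.

\smallskip\noindent\emph{Step 4: cancelling the slots.} The remainder now consists of slots. By divisibility it sums to zero over the slots at each vertex, and each colour degree is a multiple of $3$.

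(a) Choose a colour $c_0$. For each colour $c$ of degree $3k\ne0$, do the following $|k|$ times. Choose a uniformly random triangle $T$ of $H$, and add $(T,c_0)-(T,c)$, multiplied by the sign of $k$. The colour degrees sum to zero, so now they all vanish.

(b) At each vertex $v$, pair the positive slots with the negative ones, and regard a pair $(v,c)-(v,c')$ as an arc from $c$ to $c'$. These arcs split into directed cycles on $C$. For each cycle choose a new $o\in V$ uniformly. For each of its arcs, require that $\{v,o\}$ be typical, subtract the colour switch $(v,c)-(v,c')-(o,c)+(o,c')$, and draw a transformer for it. The slots at $o$ cancel around the cycle, so the remainder is now zero.

\smallskip\noindent\emph{The probability of failure.} The number of blocks and switches used is bounded by an absolute constant. So the stated requirements fail with probability $O(\sqrt\eta)$ in total. We draw $O(\log n)$ vertices and colours. By Lemma~\ref{lem:core}, each equals a given earlier one with probability $O(1/(p\tau))$. Hence the construction fails with probability at most $1/2$. When it does not fail, Fact~\ref{fact:glue} gives an absorber that consists of elements introduced along the way. Let $A_S$ be this absorber, conditioned on no failure.

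\smallskip\noindent\emph{The matrix $\rho$.} The construction has eight rounds: three in Step~1, two in Step~2, one in Step~3 and two in Step~4. The elements introduced in a round are covered by $O(1)$ \emph{gadgets}. A gadget is the set of new elements in one of the following:
\begin{itemize}
\item a block in Step~1 or~2(a);
\item a pair of blocks in Step~2(b) or~4(a);
\item a hexagon together with its three transformers;
\item a colour switch together with its transformer.
\end{itemize}
A gadget whose own requirements fail is taken to be empty.

Given the earlier rounds, the law of a gadget depends only on one element of the remainder, its \emph{root}, and on one of boundedly many \emph{types}. (The type records such things as the step and an orientation of the root. In Step~2(a) the root is arbitrary.) The only exception is a colour switch, which depends on two slots $(v,c)$ and $(v,c')$. We cover it by two gadgets: the one rooted at $(v,c)$ omits the slots of colour $c'$, and vice versa. Let $\rho_0(e,f)$ be the sum, over all types, of the probability that the gadget with root $e$ contains $f$.

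We claim that $\rho_0$ is spread. Its row sums are $O(\log n)$. Its entries are $\tO(1/(p\tau))$, since each element of a gadget contains a vertex or colour drawn for it. For the column sums, we must show that a gadget with a uniformly random root contains any given element with probability $\tO(1/(nd))$. In Step~1 this follows from Fact~\ref{fact:pi}, and in Steps~2(a) and~4(a) it is clear.

For the other types, define a \emph{diamond} to be a tuple $(a,b,x,y)$ with $a\neq b$ in which $xy$ is an edge of $H[N(a,b)]$. Each edge lies in $O(\tau^2)$ diamonds, and each vertex lies in $O(d\tau^2)$. Each remaining gadget is covered by the edges of $O(\log n)$ diamonds and by $O(\log n)$ slots. Each of these slots pairs a vertex of one of the diamonds with an independent uniform colour. So it suffices to show that each of these diamonds takes any given value with probability $O(1/(nd\tau^2))=O(1/(n^2p\tau^2))$.

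In Step~2(b) this is immediate. For a switch, the diamonds are $(a,b,w_{i-1},w_i)$. By Lemma~\ref{lem:core}(b), it is enough to show that $(a,b,v)$ takes each value with probability $O(\nu(v)/n^2)$ when $v$ is either end of the bridge. For a colour switch this holds by definition. For a hexagon on a uniformly random edge, the two estimates before Lemma~\ref{lem:F0} show that each square appears with probability
\[
O\Big(\frac1{nd}\cdot\frac1{n\tau^4}\cdot d\tau^2\Big)=O\Big(\frac1{n^2\tau^2}\Big).
\]
Summing over the other end of the bridge gives $O(1/(n^2\tau))=O(\nu(v)/n^2)$. This proves the claim.

Every root either lies in $S$ or was introduced in an earlier round. So by induction on the rounds we may take $\rho$ to be a constant multiple of $\rho_0+\rho_0^2+\dots+\rho_0^8$. \qed

\section{Absorbing a sparse set}\label{sec:global}

Put $\gamma=n^{-10^{-6}}$. In this section we build a single absorber for all divisible subsets of the reserve.

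\subsection{Representatives}\label{sec:rep}

Call a class \emph{basic} if, up to sign, it is one of $u+v$, $2v$, $c$ and $c-2v$, where $u,v\in V$ and $c\in C$. For each basic class we define a random subset of $\Omega_H$ with that class.

Choose $o\in V$ uniformly. A \emph{leg} at $x$ is a signed set $xw-wo$ with $w\in N(x,o)$ uniform, and it has class $x-o$. A \emph{cap} is a signed set $oy+oy'-yy'$, where $oyy'$ is a uniformly random triangle of $H$ at $o$, and it has class $2o$. Then:
\begin{itemize}
\item two legs and a cap give $u+v$ or $2v$;
\item the slot $(o,c)$ and a cap give $c$;
\item the slot $(o,c)$ minus two legs gives $c-2v$.
\end{itemize}
For the negative classes, change all signs. Next replace each negative element $f$ by $Q\setminus\{f\}$, for a uniformly random $Q\in\cQ(f)$. This preserves the class. Finally, condition on the event that the pairs $\{x,o\}$ used for legs are typical and that all vertices and colours drawn are new. This event has probability at least $1/2$.

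The result is a \emph{representative} of the class. It has at most $35$ elements. Its \emph{profile}, the function giving the probability that it contains $f$, is at most $n^{-1/3}$.

\begin{fact}\label{fact:rep}
Consider a list of basic classes in which each vertex is involved $\tO(\gamma d)$ times and each colour $\tO(\gamma n)$ times. Then the profiles of these classes sum to $\tO(\gamma)$ at every element.
\end{fact}

\begin{proof}
The list has length $\tO(\gamma nd)$. A cap contains a given edge with probability $O(1/(nd))$, and $(o,c)$ is a given slot of colour $c$ with probability $1/n$. Each possible leg at $x$ has probability $O(1/(n\tau))$, and an edge lies in $O(d)$ legs in all. So the probability that a leg at $x$ contains a given edge, summed over $x$, is $O(1/d)$. This proves the bound for the signed sets. The replacement step costs a constant factor, because $\pi$ has bounded column sums.
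\end{proof}

Let $\cW$ be the family of the following $O(n^2)$ functions on $\Omega$:
\begin{itemize}
\item the rows and columns of $\pi$ and of $\rho$;
\item the profiles of the basic classes;
\item for each vertex, $1/d$ times the indicator of the elements containing it;
\item for each colour, $1/n$ times the indicator of its slots.
\end{itemize}
Each $\phi\in\cW$ satisfies $\|\phi\|\le n^{-1/3}$ and $\phi(\Omega)=\tO(1)$. A set $B\subset\Omega$ is \emph{sparse} if $\phi(B)=\tO(\gamma)$ for all $\phi\in\cW$.

\subsection{Short relations}

A \emph{token} is a symbol to which a basic class has been assigned. Elements of $\Omega$ are tokens, with their own classes. A \emph{relation} is a formal sum of at most six signed tokens, possibly with repetitions, whose total class is zero.

\begin{lemma}\label{lem:relations}
Let $X\subset\Omega_H$ be sparse. There are a set of tokens containing $X$ and a family $\cR$ of relations among them with the following properties.
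\begin{enumerate}[label=\upshape(\alph*)]
\item Each vertex is involved in the classes of $\tO(\gamma d)$ tokens, and each colour in the classes of $\tO(\gamma n)$ tokens. Each token appears in $\tO(1)$ relations.
\item Every divisible $L\subset X$ is an integer combination of relations with coefficients $\tO(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:FH} to the graph formed by the edges in $X$. Triangulate each of the resulting cycles in a zigzag pattern, so that each of its vertices lies in at most three triangles. For each chord $uv$ create a new token of class $u+v$. The chords and the edges in $X$ are the \emph{edge tokens}. Each edge token lies in $\tO(1)$ triangles, and each vertex lies in $\tO(\gamma d)$ triangles and edge tokens.

For each vertex $v$ create a \emph{pool} of $\tO(\gamma d)$ tokens of class $2v$. For each colour $c$ create a pool of $\tO(\gamma n)$ tokens of class $c$. Let the size of each pool be a power of two, and identify the pool with a hypercube. Let $\cR$ consist of the following relations, where $t_v$ and $t_c$ denote tokens from the pools of $v$ and $c$.
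\begin{enumerate}[label=(R\arabic*)]
\item $e+e'+e''-t_u-t_v-t_w$, for each triangle $uvw$, with sides $e,e',e''$.
\item $2e-t_u-t_v$, for each edge token $e$, with ends $u,v$.
\item $(v,c)+t_v-t_c$, for each slot $(v,c)\in X$.
\item $3t$, for each token $t$ in the pool of a colour.
\item $t-t'$, for each two adjacent tokens in a pool.
\end{enumerate}
We make the pools large enough that no pool token is used twice in (R1)--(R3). Then (a) holds.

Let $L\subset X$ be divisible. Its edges form a graph with even degrees, so modulo $2$ they are a sum of distinct triangles. Subtract the corresponding relations (R1). Every edge token now has an even coefficient of size $\tO(1)$, which we remove using (R2). Remove the slots using (R3).

What remains is supported on the pools, has entries $\tO(1)$ and has class zero. So it sums to zero on the pool of each vertex, and to a multiple of $3$ on the pool of each colour. Make the latter sums zero using (R4), sharing the coefficients as evenly as possible.

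In a hypercube, the number of edges across any cut is at least the size of the smaller side. So by the max-flow min-cut theorem, an integer vector on a pool with sum zero and entries in $[-M,M]$ is a combination of the relations (R5) with integer coefficients in $[-M,M]$. This proves~(b).
\end{proof}

\subsection{The absorber}

\begin{lemma}\label{lem:global}
For every sparse $X\subset\Omega_H$ there is a sparse $A\subset\Omega_H\setminus X$ such that $A\cup L$ is tileable for every divisible $L\subset X$.
\end{lemma}

\begin{proof}
Let $\cR^*$ consist of $\tO(1)$ copies of $R$ and of $-R$ for each $R\in\cR$. We take enough copies that every divisible $L\subset X$ is the sum of a subfamily $\cR_L\subset\cR^*$. An \emph{occurrence} is one of the at most six signed tokens in a member of $\cR^*$.

For each occurrence $i$, take a representative $B_i$ of its signed class and a representative $B_i'$ of the opposite class. By Fact~\ref{fact:rep} and the sparseness of $X$, Lemma~\ref{lem:choose} applies with $U=X$ and $\theta=\tO(\gamma)$. So we can choose all these sets to be disjoint, with a sparse union $B$ that avoids $X$. The following sets are called \emph{pieces}.
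\begin{enumerate}[label=(P\arabic*)]
\item $\bigcup_{i\in R}B_i$, for each $R\in\cR^*$.
\item $B_i\cup B_i'$, for each occurrence $i$.
\item $B_i'\cup B_j'$, for any two occurrences of the same token with opposite signs.
\item $\{e\}\cup B_i'$, for each positive occurrence $i$ of a token $e\in X$.
\end{enumerate}
Each piece is divisible and has at most $210$ elements. Each element of $X\cup B$ lies in $\tO(1)$ pieces.

We claim that $L\cup B$ is a disjoint union of pieces whenever $L\subset X$ is divisible. Use (P1) for the members of $\cR_L$, and (P2) for the occurrences in all other members of $\cR^*$. It remains to cover $L$ and the sets $B_i'$ for the occurrences $i$ in $\cR_L$. Among these occurrences, a token in $L$ has one more positive than negative occurrence, and any other token has equally many of each. So we can finish with (P3) and (P4).

For each piece $S$, take the random absorber $A_S$ from Lemma~\ref{lem:local}. The set $X\cup B$ is sparse. Using the rows of $\rho$, we see that $A_S$ contains $\tO(\gamma)$ elements of $X\cup B$ in expectation. Using the columns, we see that $\sum_S\PP[f\in A_S]=\tO(\gamma)$ for every $f$. So by Lemma~\ref{lem:choose} we can choose the $A_S$ to be disjoint, with a sparse union that avoids $X\cup B$.

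Let $A=B\cup\bigcup_SA_S$. To tile $A\cup L$, tile $A_S\cup S$ for each piece $S$ in the partition of $L\cup B$, and tile $A_S$ for every other piece.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\noindent\emph{The reserve.} Form $X\subset\Omega_H$ by including elements independently. Each edge of $H$ is included with probability $\gamma$, and each slot $(v,c)$ with probability $\gamma|N(v)|/(2|C|)\in[\gamma/2,\gamma]$. With high probability the following hold.
\begin{enumerate}[label=(X\arabic*)]
\item $X$ is sparse.
\item At each vertex, the number of edges in $X$ differs from twice the number of slots in $X$ by $O(\sqrt d\log n)$.
\item For each $e\in\Omega$, at least $\gamma^5|\cQ(e)|/64$ blocks $Q\in\cQ(e)$ have $Q\setminus\{e\}\subset X$.
\end{enumerate}
Indeed, (X1) follows from~\eqref{eq:tail} and (X2) from Chernoff's bounds. Property (X3) follows from Janson's inequality with $k=5d$, by Fact~\ref{fact:pi}. Fix such an $X$, and let $A$ be given by Lemma~\ref{lem:global}. Note that $A$ is tileable.

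\smallskip\noindent\emph{Unused slots.} If $3\mid n$, let $Y=\emptyset$. Otherwise $6\mid d$ and $|C|\equiv1\pmod3$. Let $r\in\{1,2\}$ be the residue of $n$ modulo $3$. Then $n-r|C|$ is a nonnegative multiple of $3$. (If $r=2$, note that $3\mid d$ forces $d\le n-2$.) So we can write $n=\sum_{c\in C}m_c$ with $m_c\equiv n\pmod 3$ and $0<m_c=O(n/d)$.

Take $m_c$ copies of each colour $c$, and join a vertex $v$ to these copies if $(v,c)\notin X\cup A$. As $X\cup A$ is sparse, this balanced bipartite graph has minimum degree at least $n/2$, and so it has a perfect matching. We obtain a set $Y$ of slots, disjoint from $X\cup A$, with one slot at each vertex and $m_c$ slots of each colour $c$.

In both cases $\Omega\setminus Y$ is divisible, and it suffices to tile it. We also have $\sum_{f\in Y}\pi(e,f)\le\gamma$ for every $e$. Indeed, this sum is at most $3/|C|$ if $e$ is an edge, and $O(n/(\alpha d\tau))$ if $e$ is a slot.

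\smallskip\noindent\emph{A fractional tiling.} Let $\Omega'=\Omega\setminus(X\cup A\cup Y)$, and say that a block \emph{survives} if it lies in $\Omega'$. For each $e\in\Omega'$, all but a proportion $\tO(\gamma)$ of the blocks in $\cQ(e)$ survive.

Define $z^*$ to be $0$ outside $\Omega'$ and $1$ on the edges in $\Omega'$. On the slots in $\Omega'$ at a vertex $v$, let it take the common value that makes $z^*$ balanced at $v$. Both $\Omega\setminus Y$ and $A$ are divisible, so (X2) and~\eqref{eq:sizes} give $z^*=1\pm n^{-1/3}$ on $\Omega'$.

Let $w_0$ give weight $1/D$ to each surviving block inside $\Omega_H$. For each edge $e$ of $G-H$, let it also share a total weight of $1$ equally among the surviving blocks in $\cQ(e)$. The vector $z_0=z^*-\partial w_0$ is balanced and supported on $\Omega'\cap\Omega_H$. By Fact~\ref{fact:pi}, $\|z_0\|=O(\eta)$.

Given $z_j$, use Lemma~\ref{lem:correct} to write $z_j=\partial y_j$. Let $y_j'$ be the restriction of $y_j$ to the surviving blocks, and put $z_{j+1}=z_j-\partial y_j'$. Then $z_{j+1}$ is again balanced and supported on $\Omega'\cap\Omega_H$. Its value at $e\in\Omega'\cap\Omega_H$ is the $y_j$-weight of the blocks in $\cQ(e)$ that do not survive. Hence $\|z_{j+1}\|=\tO(\gamma)\|z_j\|\le\|z_j\|/2$.

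So $w=w_0+\sum_jy_j'$ satisfies $\partial w=z^*$. It equals $(1\pm O(\eta))/D$ on the surviving blocks inside $\Omega_H$, and it equals $w_0$ elsewhere. In particular $0\le w=O(1/(\alpha D))$.

\smallskip\noindent\emph{An almost perfect tiling.} Form a $6$-uniform hypergraph $\cH$ on $\Omega'$ by including each surviving block $Q$ independently with probability $n^{1/2}w(Q)$. By Fact~\ref{fact:pi}, each codegree has mean $O(n^{1/2}/(\alpha\tau))\le1$. So we can fix an outcome in which all degrees are $(1\pm n^{-1/5})n^{1/2}$ and all codegrees are at most $\log^2n$.

Apply Theorem~\ref{thm:EGJ} with $r=6$, $\delta=1/10$ and $\Delta=(1+n^{-1/5})n^{1/2}$. As weight functions take $\omega(Q)=\phi(Q)$, for each column $\phi$ of $\pi$ with $\phi(\Omega')\ge n^{-1/4}$. These are admissible, since
\[
\omega(E(\cH))\ge(1-2n^{-1/5})\Delta\phi(\Omega')\ge6n^{-1/3}\Delta^{1+\delta}.
\]
Let $U$ be the set of elements of $\Omega'$ that the resulting matching leaves uncovered. For every column $\phi$ of $\pi$, whether it was used or not, we have
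\begin{equation}\label{eq:leftover}
\phi(U)=O(n^{-1/36000})\le\gamma^6 .
\end{equation}

\smallskip\noindent\emph{Completing the tiling.} For $e\in U$ let $\Gamma_e=Q\setminus\{e\}$, where $Q$ is chosen uniformly from the blocks in (X3). Then $\PP[f\in\Gamma_e]\le64\gamma^{-5}\pi(e,f)\le n^{-1/3}$. By~\eqref{eq:leftover}, these probabilities sum to at most $64\gamma$ over $e\in U$. So Lemma~\ref{lem:choose} gives disjoint sets $\Gamma_e\subset X$.

We have now tiled $\Omega'$ together with a part of $X$. The rest $L$ of $X$ is divisible, because $\Omega\setminus Y$, $A$ and all blocks are divisible. Hence $A\cup L$ is tileable, and this completes a tiling of $\Omega\setminus Y$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:pack}]
Let $\tau=d^2/n$, and let $B$ be the graph of edges of $G$ that lie in fewer than $\tau/2$ triangles. As in Lemma~\ref{lem:H}, the maximum degree of $B$ is at most $b=4\lambda^2n^2/d^3\le4\eps\lambda$. Choose an integer $r\equiv d\pmod2$ with $10b+20\le r\le10b+22$. We claim that $G'=G-B$ has an $f$-factor for $f=r-\deg_B$.

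By Tutte's theorem~\cite{Tutte}, it suffices to show that all disjoint $S,S'\subset V(G)$ satisfy
\begin{equation}\label{eq:tutte}
f(S)-f(S')+\sum_{v\in S'}\deg_{G'-S}(v)\ge k,
\end{equation}
where $k$ counts the components $U$ of $G'-S-S'$ for which $f(U)+e_{G'}(U,S')$ is odd. By Theorem~\ref{thm:EML}, at least $d/3$ edges of $G'$ leave any nonempty set of at most $n/2$ vertices. So $G'$ is connected, and~\eqref{eq:tutte} holds for $S=S'=\emptyset$ because $f(V(G))$ is even. In all other cases $k\le3(|S|+|S'|)+1\le4(|S|+|S'|)$.

If $|S|\ge2|S'|$, the left side of~\eqref{eq:tutte} is at least $0.9r|S|-r|S'|\ge8|S|$. If $|S|<2|S'|$, then $|S|<2n/3$, and by Theorem~\ref{thm:EML} the left side is at least $(d/3-2\lambda-b-r)|S'|\ge12|S'|$. This proves the claim.

Deleting $B$ and the $f$-factor leaves an $(n,d-r,\lambda+r)$-graph in which each edge lies in at least $\tau/2-2r\ge\tau/3$ triangles. By~\eqref{eq:sizes} we have $\lambda+r\le4\eps(d-r)^3/n^2$. So for small $\eps$, Theorem~\ref{thm:main} with $\alpha=1/3$ gives $(d-r)/2$ edge-disjoint triangle-factors.
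\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We construct a graph with signs on its edges such that every triangle is positive but the product of all the signs is negative. The signs come from quadratic forms in characteristic two, in the manner of the Kerdock and Delsarte--Goethals codes~\cite{DG}.

Let $\FF=\FF_q$ and $\psi(t)=(-1)^{\operatorname{Tr}(t)}$, and note that $\psi(t^2)=\psi(t)$. If $g$ is an anisotropic binary quadratic form over $\FF$, then no three of the $q^2$ points $(x,y,g(x,y))\in\FF^3$ are collinear. Let $\mathcal O$ consist of $m=q^2-1$ of these points.

Define a graph $G_0$ on $\mathcal O\times\FF^3$, and call the sets $\{a\}\times\FF^3$ its \emph{fibres}. For $x=(a,h)$ and $y=(a',h')$, write $b=a+a'$ and $k=h+h'$. Join $x$ and $y$ if
\[
b\ne0\qquad\text{and}\qquad k\cdot b=\sqrt{b_1b_2b_3}.
\]
Each vertex has $q^2$ neighbours in every other fibre. Two adjacent vertices have $q$ common neighbours in every third fibre, since these are given by two independent linear equations. So $G_0$ is $(m-1)q^2$-regular, and each edge lies in $(m-2)q$ triangles.

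\smallskip\noindent\emph{Eigenvalues.} For each $j\in\FF^3$, the adjacency operator preserves the space of functions $(a,h)\mapsto\phi(a)\psi(j\cdot h)$. It acts on $\phi$ by a symmetric matrix with zero diagonal. The $(a,a')$ entry is $\pm q^2$ if $j\in\FF b$, and $0$ otherwise. For $j=0$ this matrix is $q^2(J-I)$. For $j\ne0$ it has at most one nonzero entry in each row, because no three points of $\mathcal O$ are collinear. So all nontrivial eigenvalues of $G_0$ lie in $[-q^2,q^2]$.

\smallskip\noindent\emph{Signs.} For $x=(a,h)$, define a unit vector $u_x\in\RR^{\FF^3}$ by
\[
u_x(v)=q^{-3/2}\psi(f_x(v)),\qquad f_x(v)=a_1v_2v_3+a_2v_3v_1+a_3v_1v_2+h\cdot v .
\]
The vectors of each fibre form an orthonormal basis. Let $x$ and $y$ lie in different fibres, and put $f=f_x+f_y$. Then $f(v+v')=f(v)+f(v')+\det(b,v,v')$. Consequently
\[
\langle u_x,u_y\rangle^2=q^{-6}\sum_{v,v'}\psi\big(f(v)+\det(b,v,v')\big)=q^{-3}\sum_{t\in\FF}\psi(f(tb))=q^{-3}\sum_{t\in\FF}\psi\big(t^2(b_1b_2b_3+(k\cdot b)^2)\big).
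\]
This is $q^{-2}$ if $x$ and $y$ are adjacent, and $0$ otherwise. So the Gram matrix of the $u_x$ is $I+\sigma/q$, where $\sigma$ is a signed adjacency matrix of $G_0$.

The Gram matrix of $m$ orthonormal bases has eigenvalue $m$ with multiplicity $q^3$, and its other eigenvalues are zero. Hence
\[
\operatorname{tr}\sigma^3=q^3\big(q(m-1)\big)^3-(m-1)q^3\cdot q^3=mq^3\cdot(m-1)q^2\cdot(m-2)q .
\]
This is exactly the number of ordered triangles in $G_0$. Therefore the product of the signs on every triangle is $+1$.

The edges between two fibres form disjoint copies of $K_{q^2,q^2}$. Let $x$ and $x'$ be distinct vertices on the same side of one such copy. Expanding $\langle u_x,u_{x'}\rangle=0$ in the basis of the other fibre gives $\sum_y\sigma(x,y)\sigma(x',y)=0$, where $y$ runs over the other side. So this copy contains a $4$-cycle $xyx'y'$ whose signs have product $-1$.

\smallskip\noindent\emph{Fixing the parity.} Replace each vertex by an independent set of size $s$, and each edge by a complete bipartite graph with the same sign. This multiplies the degree, the nonzero eigenvalues and the number of triangles on an edge by $s$. All triangles are still positive, and there is still a negative $4$-cycle $xyx'y'$ between two fibres.

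Arrange the fibres cyclically so that these two are consecutive. Choose a perfect matching between every two consecutive fibres, including the edges $xy$ and $x'y'$. The union of these matchings is a $2$-factor. Replacing $xy$ and $x'y'$ by $xy'$ and $x'y$ gives another $2$-factor, with the opposite product of signs. So we can delete one of the two to obtain a graph $G$ in which the product of all signs is $-1$.

This graph has no triangle decomposition. The deletion lowers the degree by $2$, moves the eigenvalues by at most $2$, and destroys at most four triangles on each remaining edge. So $G$ has the stated parameters. \qed

\section{Concluding remarks}\label{sec:remarks}

Together with Morris's theorem, our results show that the conditions for one triangle-factor and for a decomposition into triangle-factors differ by a factor of order $d/n$. The obstruction in Theorem~\ref{thm:lower} concerns only a single parity, and it says nothing about approximate decompositions. It would be interesting to know whether $\lambda=o(d^2/n)$ and $3\mid n$ already give $(1-o(1))d/2$ edge-disjoint triangle-factors.

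We have treated triangles only. For $K_t$ with $t\ge4$, the analogue of the walks in Section~\ref{sec:local} is a pair of edge-disjoint $K_{t-1}$-packings inside the common neighbourhood of two vertices. The expander mixing lemma finds copies of $K_{t-1}$ there when $\lambda\le\eps d^t/n^{t-1}$. We ask whether this condition, with the divisibility conditions and a lower bound on the number of triangles on each edge, forces a decomposition into $K_t$-factors.

\end{document}
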